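\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{{\bf Remark}}
\newtheorem*{definition}{{\bf Definition}}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Embeddability with polynomial distortion]{Bi-Lipschitz embeddability of nonnegatively curved spaces into Euclidean space with polynomial distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alexandrov spaces of nonnegative curvature and dimension $n$ embed bi-Lipschitzly into Euclidean space, but the known bounds on the distortion grow faster than exponentially in $n$, even for flat orbifolds. We obtain distortion $O(n\sqrt{\log n})$ in dimension $O(n^3\log^3n)$, by gluing local maps along $O(n)$ Whitney decompositions. The same gluing embeds every $N$-point subset of a space of Markov type $2$ with the optimal distortion $O(\sqrt{\log N})$.
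\end{abstract}

\maketitle

\section{Introduction}

A map $f$ from a metric space $(X,d)$ to a Euclidean space has distortion at most $D$ if there is $s>0$ such that
\begin{equation*}
s\cdot d(x,y)\leq |f(x)-f(y)|\leq D\cdot s\cdot d(x,y)
\end{equation*}
for all $x,y\in X$. Such a map carries Euclidean estimates and algorithms over to $X$, at a price governed by $D$ and by the dimension of the target. Thus, for a class of spaces, one asks whether these maps exist and how fast the two parameters must grow.

The doubling condition is necessary for existence. It is not sufficient, as the Heisenberg group shows, and by a recent preprint \cite{OpenAI} it is not sufficient even for subsets of Hilbert space. On the positive side, Seo \cite{Seo1,Seo2} embedded the Grushin plane by taking a Whitney decomposition of the complement of the singular line. Local embeddings of the Whitney boxes are cut off and sorted into finitely many colors, and the distance to the singular line serves as one more coordinate.

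For nonnegatively curved spaces, the question of growth begins with flat tori. Khot and Naor \cite{KN} found $n$-dimensional flat tori that require distortion of order $\sqrt n$, even in Hilbert space. Haviv and Regev \cite{HR} proved the upper bound $O(n\sqrt{\log n})$ for all flat tori, and Agarwal, Regev and Tang \cite{ART} lowered it to $O(\sqrt{n\log n})$. These upper bounds depend on lattice reduction. Eriksson-Bique \cite{EB} embedded all complete flat and elliptic orbifolds, with distortion $\exp(O(n^4\log n))$. Among his open problems, he suggested that the true growth is polynomial. Zolotov \cite{Zolotov} then embedded every $n$-dimensional Alexandrov space of nonnegative curvature, with constants depending only on $n$. His proof applies an extension theorem of Seo's type inductively. The distortion is multiplied at each step, so no polynomial bound results.

One can also measure a space by its number of points $N$. Bourgain \cite{Bourgain} showed that distortion $O(\log N)$ is always possible. Andoni, Naor and Neiman \cite{ANN} showed that subsets of the nonnegatively curved Wasserstein space $\mathcal P_2(\R^3)$ can require distortion of order $\sqrt{\log N}$, and asked whether Bourgain's bound can be improved there. Such spaces have Markov type $2$, as does $L_p$ for $2\le p<\infty$. Under this hypothesis, the bound $O(\sqrt{\log N})$ was known for average distortion \cite{Naor}. Recently, Chang, Naor and Ren \cite{CNR} obtained distortion $O(\sqrt{\log N})$ for subsets of $L_1$, and Naor and Ren \cite{NR} obtained $p^3(\log N)^{1/2+o(1)}$ for subsets of $L_p$ with $p>2$. We know of no earlier bound $o(\log N)$ for general nonnegatively curved spaces.

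In this paper, we apply Seo's construction to fewer than $4n$ singular sets side by side. The $j$-th set consists of the points that do not see $j$ almost orthogonal directions. No step uses the embedding built in another, so the losses add instead of multiplying. A coloring by $O(n\log n)$ partitions keeps the dimension polynomial. The maps used at a single scale come from an entropy estimate for Markov chains.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for $n\geq2$, every Alexandrov space of nonnegative curvature and dimension at most $n$ embeds with distortion at most $Cn\sqrt{\log n}$ into a Euclidean space of dimension at most $Cn^3\log^3n$.
\end{theorem}

This applies to complete flat and elliptic orbifolds, and so it answers Eriksson-Bique's question. It also applies to the quotient of $\R^n$ by any closed group of isometries.

\begin{theorem}\label{finite}
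Every $N$-point metric space with Markov type $2$ constant $M$, where $N\geq2$, embeds into Euclidean space with distortion $O(M\sqrt{\log N})$. In particular, $N$-point subsets of nonnegatively curved Alexandrov spaces of any dimension embed with distortion $O(\sqrt{\log N})$, and $N$-point subsets of $L_p$, $2\leq p<\infty$, embed with distortion $O(\sqrt{p\log N})$.
\end{theorem}

By the examples of \cite{ANN}, the bound for Alexandrov spaces in Theorem \ref{finite} is optimal up to the constant.

\section{Preliminaries}

In this section, we state the results that we quote and prove the gluing lemmas. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line, and $n\geq 2$. Open and closed balls are written $B(x,r)$ and $\overline B(x,r)$. A set is $r$-separated if its distinct points are at distance at least $r$. We write $t_+=\max(t,0)$, and apply this to vectors coordinatewise.

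\medskip
\noindent{\bf Alexandrov spaces}. These are complete length spaces satisfying Toponogov's triangle comparison. The dimension enters only through the following fact.

\begin{theorem}[{\cite[Proposition 10.6.10]{BBI}}]\label{log}
Let $Y$ be an Alexandrov space of nonnegative curvature and dimension at most $n$. For each $x\in Y$ there is a map $\lambda_x:Y\to\R^n$ such that
\begin{equation*}
|\lambda_x(a)|=d(x,a)\quad\text{and}\quad|\lambda_x(a)-\lambda_x(b)|\geq d(a,b)\qquad\text{for all } a,b\in Y.
\end{equation*}
\end{theorem}

Comparing volumes in $\R^n$, we get
\begin{equation}\label{pack}
\#E\leq(1+2R/r)^n\quad\text{for every $r$-separated set } E\subset\overline B(x,R).
\end{equation}

\noindent{\bf Markov type}. A metric space $X$ has Markov type $2$ with constant $M\geq1$ \cite{Ball} if
\begin{equation*}
\mathbb E\,d(f(Z_k),f(Z_0))^2\leq M^2k\,\mathbb E\,d(f(Z_1),f(Z_0))^2\qquad(k\geq1)
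\end{equation*}
for every stationary reversible Markov chain $(Z_k)$ on a finite set and every map $f$ from that set to $X$. The property passes to subsets. One can take $M=1+\sqrt2$ for nonnegatively curved Alexandrov spaces of any dimension \cite{Ohta}, and $M=4\sqrt{p-1}$ for $L_p$ with $2\le p<\infty$ \cite{NPSS}.

We need the version in continuous time. Let $X$ be finite, let $\pi$ be a positive probability measure on $X$, and let $A(x,y)\geq0$ be symmetric. Put
\begin{equation}\label{chain}
Qf(x)=\frac1{\pi(x)}\sum_yA(x,y)\bigl(f(y)-f(x)\bigr),\qquad P_t=e^{tQ}.
\end{equation}
For large $k$, the matrix $I+\frac tkQ$ is stochastic and reversible with respect to $\pi$. Applying the definition to it and letting $k\to\infty$ gives
\begin{equation}\label{markov}
\sum_{x,y}\pi(x)P_t(x,y)d(x,y)^2\leq M^2t\sum_{x,y}A(x,y)d(x,y)^2.
\end{equation}

\noindent{\bf Maps on Hilbert space}. Let $H$ be a Hilbert space and $b>0$. By Schoenberg's theorem \cite{Sch}, there is a map $T_b$ from $H$ to a Hilbert space with $\langle T_bu,T_bv\rangle=b^2e^{-|u-v|^2/(2b^2)}$. Therefore,
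\begin{equation}\label{trunc}
|T_bu|=b,\qquad\tfrac12\min(|u-v|,b)\leq|T_bu-T_bv|\leq|u-v|.
\end{equation}
Also, let $E\subset H$ be finite. By the Johnson--Lindenstrauss lemma \cite{JL} and Kirszbraun's extension theorem, there is a $1$-Lipschitz map $J:H\to\R^q$, with $q\leq C\log(1+\#E)$, such that
\begin{equation}\label{JL}
J(0)=0,\qquad|Ju-Jv|\geq\tfrac12|u-v|\quad\text{for } u,v\in E.
\end{equation}

Now we turn to gluing. A Lipschitz function $\rho\geq0$ defines a singular set $\{\rho=0\}$, and the layers $\{2^k\leq\rho<2^{k+1}\}$ form a Whitney decomposition of its complement. The next lemma is the construction of \cite{Seo1} for these layers. Similar cutoffs appear in \cite{Lee}.

\begin{lemma}[Gluing along a Whitney decomposition]\label{whitney}
Let $\rho:X\to[0,\infty)$ be $1$-Lipschitz. For each $k\in\mathbb Z$, let $g_k:X\to\R^q$ be $K$-Lipschitz with $|g_k|\leq K2^k$. Then there is a $23K$-Lipschitz map $\Phi:X\to\R^{5q+1}$ such that, for all $x,y\in X$,
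\begin{equation*}
|\Phi(x)-\Phi(y)|\geq\tfrac14|g_k(x)-g_k(y)|\quad\text{if}\quad2^k\leq\rho(x)<2^{k+1}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be $4$-Lipschitz, equal to $1$ on $[\frac12,4]$ and equal to $0$ outside $(\frac14,8)$. Put $\chi_k=\chi(2^{-k}\rho)$, so that $\chi_kg_k$ is $5K$-Lipschitz. Color the layers by $k$ modulo $5$, and define
\begin{equation*}
\Phi=(K\rho,G_0,\ldots,G_4),\qquad G_i=\sum_{k\equiv i\ (\mathrm{mod}\ 5)}\chi_kg_k.
\end{equation*}
At each point, at most one term of $G_i$ is nonzero. Hence $G_i$ is $10K$-Lipschitz and $\Phi$ is $23K$-Lipschitz.

Let $2^k\leq\rho(x)<2^{k+1}$. If $2^{k-1}\leq\rho(y)\leq2^{k+2}$, then the map $G_i$ with $i\equiv k$ equals $g_k$ at both $x$ and $y$. Otherwise,
$K|\rho(x)-\rho(y)|\geq K2^{k-1}\geq\frac14|g_k(x)-g_k(y)|$.
\end{proof}

Inside a layer, coloring balls greedily would take exponentially many colors. We use a few partitions instead. The following lemma is known \cite{ABN,GK}, and we include a proof.

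\begin{lemma}[A coloring by partitions]\label{color}
Let $X$ be a finite metric space satisfying \eqref{pack}, and let $t>0$. There are $m\leq Cn\log n$ partitions of $X$ into pieces of diameter at most $1000nt$ such that each ball $\overline B(x,2t)$ lies in a single piece for at least $m/2$ of the partitions.
\end{lemma}

\begin{proof}
Rescale so that $1000nt=1$. Let $Z$ be a maximal $\frac14$-separated set, and put
\begin{equation*}
\beta=20n,\qquad w_z(x)=\bigl(e^{-\beta d(x,z)}-e^{-\beta/2}\bigr)_+\quad(z\in Z).
\end{equation*}
Take independent standard exponential variables $\xi_z$, and assign $x$ to the point $z$ that minimizes $\xi_z/w_z(x)$. Then $d(x,z)<\frac12$, so the pieces have diameter at most $1$.

Let $w_z^-$ and $w_z^+$ be the minimum and the maximum of $w_z$ on $\overline B(x,3t)$. The whole ball is assigned to $z$ if $\xi_z/w_z^-<\xi_{z'}/w_{z'}^+$ for all $z'\neq z$. This event has probability at least $w_z^-/\sum_{z'}w_{z'}^+$. If $w_z^+>0$, then $d(x,z)<1$ and
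\begin{equation*}
w_z^+-w_z^-\leq6\beta t\,(w_z^++e^{-\beta/2}).
\end{equation*}
There are at most $9^n$ such $z$, and $\sum_zw_z^+\geq e^{-\beta/4}-e^{-\beta/2}\geq9^ne^{-\beta/2}$. Hence $\sum_z(w_z^+-w_z^-)\leq12\beta t\sum_zw_z^+\leq\frac14\sum_zw_z^+$. So the ball lies in one piece with probability at least $\frac34$.

Take $m$ independent copies of this partition. For $x$ in a maximal $t$-separated set, consider the event that $\overline B(x,3t)$ lies in one piece for fewer than $m/2$ copies. By Hoeffding's inequality, its probability is at most $e^{-m/8}$. It depends only on the variables attached to $B(x,1)$, so it is independent of the family of events whose centers lie outside $\overline B(x,2)$. At most $(1+4000n)^n$ centers lie in that ball. By the Lov\'asz local lemma, all the events can be avoided once $e\cdot e^{-m/8}(1+4000n)^n\leq1$. Finally, every ball $\overline B(y,2t)$ lies in one of the balls $\overline B(x,3t)$.
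\end{proof}

\begin{lemma}[Gluing at a fixed scale]\label{local}
Let $X$, $t$ and $m$ be as in Lemma \ref{color}, and let $0<b\leq t$. Suppose that each set $P\subset X$ of diameter at most $1000nt$ carries a $1$-Lipschitz map $f_P:P\to\R^q$ with $|f_P|\leq b$. Then there is a $2$-Lipschitz map $f:X\to\R^{mq}$ with $|f|\leq b$ such that
\begin{equation*}
|f(x)-f(y)|\geq\tfrac12\min_{P\ni x,y}|f_P(x)-f_P(y)|\quad\text{if}\quad d(x,y)\leq t.
\end{equation*}
\end{lemma}

\begin{proof}
For the $i$-th partition, let $P$ be the piece containing $x$ and set
\begin{equation*}
f_i(x)=\min\bigl(1,\dist(x,X\setminus P)/t\bigr)\cdot f_P(x).
\end{equation*}
This map is $2$-Lipschitz on each piece. If $x$ and $y$ lie in different pieces, then $|f_i(x)|$ and $|f_i(y)|$ are at most $d(x,y)$. Thus $f_i$ is $2$-Lipschitz on $X$. If $\overline B(x,2t)\subset P$ and $d(x,y)\leq t$, then $f_i=f_P$ at $x$ and $y$. Hence $f=m^{-1/2}(f_1,\ldots,f_m)$ has the stated properties.
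\end{proof}

\section{Proof of Theorem \ref{main}}

The proof treats two kinds of pairs. Pairs whose distance is within a power of $n$ of their Whitney scale are separated by maps built at a single scale. Much closer pairs are separated by distance functions. We construct the two kinds of maps first and glue them at the end.

\subsection{An embedding theorem at a single scale}

The next lemma holds in every finite metric space. Bounds in terms of local growth are the input of measured descent \cite{KLMN,CNR}. Our proof combines the use of Markov type in \cite{Naor} with the principle, familiar from \cite{BDKY}, that slow entropy growth lets nearby random walks be coupled.

\begin{lemma}\label{entropy}
Let $X$ be a finite metric space with Markov type $2$ constant $M$. Let $r>0$, and let $\mu$ be a measure on $X$ that is positive on every ball of radius $r/6$. Put
\begin{equation*}
\kappa(x)=1+\log\frac{\mu(B(x,2r))}{\mu(B(x,r/6))}.
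\end{equation*}
Then there is a $1$-Lipschitz map $\varphi$ from $X$ to a Euclidean space such that
\begin{equation*}
|\varphi(x)-\varphi(y)|\geq\frac r{300M\sqrt{\kappa(x)}}\quad\text{if}\quad d(x,y)\geq r.
\end{equation*}
\end{lemma}

\begin{proof}
Suppose that there is no such map, and put $\gamma=(r/300M)^2$. Call an ordered pair $(x,y)$ far if $d(x,y)\geq r$. The functions $\sigma(x,y)=|\varphi(x)-\varphi(y)|^2$, with $\varphi$ any map into a Euclidean space, form a convex cone $\mathcal C$. The image of $\mathcal C$ under
\begin{equation*}
\sigma\longmapsto\bigl((\sigma(x,y))_{x\neq y},\ (\kappa(x)\sigma(x,y))_{(x,y)\text{ far}}\bigr)
\end{equation*}
misses the open convex set $\{(p,q):p(x,y)<d(x,y)^2,\ q(x,y)>\gamma\}$. So some nonzero functional $\sum Ap-\sum Dq$ is nonnegative on the image and nonpositive on the open set. The second property gives $A\geq0$, $D\geq0$ and $\sum Ad^2\leq\gamma\sum D$. In particular, $D\neq0$. After normalizing and symmetrizing, $D$ is a probability measure on far pairs, $A$ is symmetric, and
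\begin{equation}\label{dual}
\sum_{x,y}A\,d^2\leq\gamma,\qquad\sum_{x,y}D(x,y)\kappa(x)\sigma(x,y)\leq\sum_{x,y}A\,\sigma\quad(\sigma\in\mathcal C).
\end{equation}
Let $\pi$ be the average of the two marginals of $D$ and the uniform probability measure on $X$. Define $P_t$ by \eqref{chain}.

First, we attach a random label to each point. Put $s=r/3$ and
\begin{equation*}
\ell(x)=\Bigl\lceil1+\log\frac{\mu(B(x,4s))}{\mu(B(x,s))}\Bigr\rceil.
\end{equation*}
A label is a pair $\alpha=(z,\ell)$, where $\mu(z)>0$ and $\ell$ is a value of this function. Set
\begin{equation*}
u_\alpha(x)=\begin{cases}\dfrac{\mu(z)}{\mu(B(x,s))}&\text{if } z\in B(x,s),\ \ell=\ell(x),\\[2mm]0&\text{otherwise,}\end{cases}
\qquad\delta_\alpha=\frac{e^{-\ell}\mu(z)}{10\,\mu(B(z,3s))}.
\end{equation*}
Then $\sum_\alpha u_\alpha(x)=1$. If $u_\alpha(x)>0$, then $B(z,3s)\subset B(x,4s)$, so
\begin{equation}\label{label}
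\log\bigl(1+u_\alpha(x)/\delta_\alpha\bigr)\leq\log(1+10e^{2\ell-1})\leq4\ell.
\end{equation}

Next, we find a time at which the evolved labels have small energy. Put $h_\alpha=P_tu_\alpha$ and $\Psi_\alpha(h)=(h+\delta_\alpha)\log(1+h/\delta_\alpha)-h$. Define
\begin{align*}
S(t)&=\sum_{\alpha=(z,\ell)}\frac1\ell\sum_x\pi(x)\Psi_\alpha(h_\alpha(x)),\\
\sigma_t(x,y)&=\sum_{\alpha=(z,\ell)}\frac1\ell\Bigl(\sqrt{h_\alpha(x)+\delta_\alpha}-\sqrt{h_\alpha(y)+\delta_\alpha}\Bigr)^2.
\end{align*}
Note that $\sigma_t\in\mathcal C$. For $h\geq0$ we have $0\leq\Psi_\alpha(h)\leq h\log(1+h/\delta_\alpha)$. Hence $S\geq0$, and $S(0)\leq4$ by \eqref{label}. Since $\Psi_\alpha'(h)=\log(1+h/\delta_\alpha)$, summation by parts gives
\begin{align*}
-S'(t)&=\sum_{\alpha=(z,\ell)}\frac1{2\ell}\sum_{x,y}A(x,y)\bigl(h_\alpha(x)-h_\alpha(y)\bigr)\log\frac{h_\alpha(x)+\delta_\alpha}{h_\alpha(y)+\delta_\alpha}\\
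&\geq2\sum_{x,y}A\,\sigma_t,
\end{align*}
where we used $(a-b)\log(a/b)\geq4(\sqrt a-\sqrt b)^2$. Therefore, we can fix $t\leq32$ with
\begin{equation}\label{energy}
\sum_{x,y}A\,\sigma_t\leq\tfrac1{16}.
\end{equation}

Call $x$ slow if $P_t(x,B(x,s/2))\geq\frac9{10}$. Let $(x,y)$ be a far pair of slow points, and let $I$ be the set of labels $(z,\ell)$ with $z\in B(x,3s/2)$ and $\ell\leq2\kappa(x)$. We observe the following.
\begin{itemize}
\item If $x'\in B(x,s/2)$, then $B(x',s)\supset B(x,r/6)$ and $B(x',4s)\subset B(x,2r)$, so $\ell(x')\leq2\kappa(x)$. Thus all labels of $x'$ lie in $I$, and $\sum_Ih_\alpha(x)\geq\frac9{10}$.
\item If $y'\in B(y,s/2)$, then no label of $y'$ lies in $I$, because $d(x,y)\geq3s$. Thus $\sum_Ih_\alpha(y)\leq\frac1{10}$.
\item If $z\in B(x,3s/2)$, then $B(z,3s)\supset B(x,3s/2)$. Thus $\sum_I\delta_\alpha\leq\frac1{10}$.
\end{itemize}
By the triangle inequality in $\R^I$,
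\begin{equation*}
\sigma_t(x,y)\geq\frac{(\sqrt{9/10}-\sqrt{2/10})^2}{2\kappa(x)}\geq\frac1{8\kappa(x)}.
\end{equation*}
By \eqref{dual} and \eqref{energy}, the pairs of slow points have $D$-measure at most $\frac12$. So the points that are not slow have $\pi$-measure at least $\frac16$. Now \eqref{markov} and \eqref{dual} give
\begin{equation*}
\frac{r^2}{2160}=\frac16\cdot\frac1{10}\cdot\Bigl(\frac s2\Bigr)^2\leq\sum_{x,y}\pi(x)P_t(x,y)d(x,y)^2\leq32M^2\gamma=\frac{32\,r^2}{90000},
\end{equation*}
which is false.
\end{proof}

For the rest of this section, $X$ is a finite subset of a nonnegatively curved Alexandrov space of dimension at most $n$.

\subsection{Co-Lipschitz maps near the Whitney scale}

We reduce the dimension in Lemma \ref{entropy} locally, by the method of \cite{GK}.

\begin{lemma}\label{single}
For each $r>0$ there is a $2$-Lipschitz map $\psi_r:X\to\R^q$, with $q\leq Cn^2\log^2n$, such that $|\psi_r|\leq r/\sqrt n$ and
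\begin{equation*}
|\psi_r(x)-\psi_r(y)|\geq cr/\sqrt n\quad\text{if}\quad r\leq d(x,y)\leq2r.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mu$ be the counting measure on a maximal $r/6$-separated subset of $X$. By \eqref{pack}, $\kappa\leq1+n\log25\leq4n$. Put $b=r/\sqrt n$, and compose the map of Lemma \ref{entropy} with $T_b$. We get a $1$-Lipschitz map $\varphi$ with $|\varphi|=b$ such that $|\varphi(x)-\varphi(y)|\geq c_1b$ when $d(x,y)\geq r$. Here $c_1>0$ is absolute.

Let $t=2r$, and let $P$ have diameter at most $1000nt$. A maximal $c_1b/10$-separated subset $P'$ of $P$ has at most $(Cn)^{2n}$ points. Take $J$ as in \eqref{JL} for $E=\varphi(P')$, and put $f_P=J\circ\varphi$. This map is $1$-Lipschitz, is bounded by $b$, and has at most $Cn\log n$ coordinates. Let $x,y\in P$ with $d(x,y)\geq r$. Comparing with the nearest points of $P'$, we obtain
\begin{equation*}
|f_P(x)-f_P(y)|\geq\tfrac12\bigl(c_1b-\tfrac15c_1b\bigr)-\tfrac15c_1b=\tfrac15c_1b.
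\end{equation*}
Lemma \ref{local} now gives $\psi_r$.
\end{proof}

\subsection{Co-Lipschitz maps below the Whitney scale}

If the distance functions at hand fail to separate a close pair, that pair supplies a new, almost orthogonal direction. This idea goes back to Gromov's lemma on critical points \cite{Gromov}, and Zolotov \cite{Zolotov} used it for embeddings. We measure orthogonality in the $\ell_2$ sense, which allows only $O(n)$ directions and is stable when the base point moves.

For $a,b\neq x$, the cosine of the comparison angle at $x$ is
\begin{equation*}
\cos_x(a,b)=\frac{d(x,a)^2+d(x,b)^2-d(a,b)^2}{2\,d(x,a)\,d(x,b)}.
\end{equation*}

\begin{definition}
Put $\varepsilon=1/(8\sqrt n)$. A sequence $a_1,\ldots,a_j$ of points of $X\setminus B$ is a frame of length $j$ on $B\subset X$ if
\begin{equation*}
\sum_{i<l}\bigl(\cos_x(a_i,a_l)\bigr)_+^2\leq\varepsilon^2\qquad\text{for all } x\in B \text{ and } l\leq j.
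\end{equation*}
Its chart is the map $F=(d(\cdot,a_1),\ldots,d(\cdot,a_j))$.
\end{definition}

\begin{lemma}\label{frame}
Let $a_1,\ldots,a_j$ be a frame on a nonempty set $B$, with chart $F$.
\begin{enumerate}
\item We have $j<4n$.
\item If $x,y\in B$ and both points are at distance at least $10\sqrt n\,d(x,y)$ from every $a_i$, then $|F(x)-F(y)|\leq3d(x,y)$.
\item Suppose that $B\supset B(x,s)$, that $0<d(x,y)\leq s/(40n)$, and that $|F(x)-F(y)|\leq\frac\varepsilon4d(x,y)$. Then $a_1,\ldots,a_j,y$ is a frame on $B(x,\frac\varepsilon{20}d(x,y))$.
\end{enumerate}
\end{lemma}

\begin{proof}
An initial segment of a frame is a frame, so we may assume $j\leq4n$. Fix $x\in B$, and consider the unit vectors $u_i=\lambda_x(a_i)/d(x,a_i)$ given by Theorem \ref{log}. Their Gram matrix $G$ satisfies $G_{il}\leq\cos_x(a_i,a_l)$. Hence
\begin{equation}\label{gram}
\sum_{i\neq l}(G_{il})_+^2\leq2j\varepsilon^2\leq\tfrac18.
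\end{equation}

(1) By \eqref{gram} and the Cauchy--Schwarz inequality, $\sum_{i,l}(G_{il})_+\leq j+j/\sqrt8$. Since $\sum_{i,l}G_{il}\geq0$, it follows that $\sum_{i,l}|G_{il}|\leq3j$. The matrix $G$ has rank at most $n$ and entries in $[-1,1]$, so
\begin{equation*}
j^2=(\tr G)^2\leq n\sum_{i,l}G_{il}^2\leq3nj.
\end{equation*}
This excludes $j=4n$.

(2) Write $\delta=d(x,y)$ and $v=\lambda_x(y)$, and let $w_i=(-\langle u_i,v\rangle)_+$. As the $w_i$ are nonnegative, \eqref{gram} gives $|\sum_iw_iu_i|^2\leq2|w|^2$. Therefore,
\begin{equation*}
|w|^2=-\Bigl\langle\sum_iw_iu_i,v\Bigr\rangle\leq\sqrt2\,|w|\,\delta,
\end{equation*}
that is, $|w|\leq\sqrt2\,\delta$. Moreover,
\begin{equation*}
d(y,a_i)\leq|\lambda_x(a_i)-v|\leq d(x,a_i)+w_i+\frac{\delta^2}{2d(x,a_i)}.
\end{equation*}
Thus $|(F(y)-F(x))_+|\leq\sqrt2\,\delta+\sqrt j\,\delta/(20\sqrt n)\leq2\delta$. The same bound holds with $x$ and $y$ exchanged, and (2) follows.

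(3) Again write $\delta=d(x,y)$. Let $x'\in B(x,\varepsilon\delta/20)$ and $\delta'=d(x',y)$. Then $0.9\delta\leq\delta'\leq1.1\delta$, and both $x$ and $x'$ are at distance at least $s/2$ from every $a_i$. By (2),
\begin{equation*}
|F(x')-F(y)|\leq\tfrac3{20}\varepsilon\delta+\tfrac14\varepsilon\delta=\tfrac25\varepsilon\delta.
\end{equation*}
The inequality $R^2-R'^2\leq2R(R-R')$ gives
\begin{equation*}
\cos_{x'}(a_i,y)\leq\frac{d(x',a_i)-d(y,a_i)}{\delta'}+\frac{\delta'}{2d(x',a_i)}.
\end{equation*}
Consequently,
\begin{equation*}
\Bigl(\sum_{i\leq j}\bigl(\cos_{x'}(a_i,y)\bigr)_+^2\Bigr)^{1/2}\leq\frac49\varepsilon+2\sqrt n\cdot\frac{1.1\delta}s\leq\frac49\varepsilon+0.44\,\varepsilon<\varepsilon.
\end{equation*}
The conditions for $l\leq j$ hold because $x'\in B$.
\end{proof}

Now we define the functions that give our Whitney decompositions:
\begin{equation*}
\rho_j(x)=\sup\{s>0:\text{there is a frame of length $j$ on } B(x,s)\},
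\end{equation*}
with $\rho_j(x)=0$ if there is no such $s$. We have $\rho_j\leq\diam X$, and $\rho_j$ is $1$-Lipschitz because $B(y,s-d(x,y))\subset B(x,s)$. A single point is a frame on any set that omits it. Together with Lemma \ref{frame} (1), this gives
\begin{equation}\label{ends}
\rho_1(x)\geq d(x,y)\quad\text{for all } y\in X,\qquad\rho_{4n}=0.
\end{equation}

\begin{lemma}\label{chart}
For $1\leq j<4n$ and $k\in\mathbb Z$, there is a $2$-Lipschitz map $\eta_{j,k}:X\to\R^q$, with $q\leq Cn^2\log n$ and $|\eta_{j,k}|\leq2^k$, that has the following property. If
\begin{equation*}
\rho_j(x)\geq2^k,\qquad d(x,y)\leq\frac{2^k}{2\cdot10^5n^2}\qquad\text{and}\qquad\rho_{j+1}(x)<\frac\varepsilon{20}d(x,y),
\end{equation*}
then $|\eta_{j,k}(x)-\eta_{j,k}(y)|\geq\frac\varepsilon{48}d(x,y)$.
\end{lemma}

\begin{proof}
Put $s=2^k$, $t=s/(10^5n^{3/2})$ and $\tau=t/(2\sqrt n)$. Define $\Theta:\R^j\to\mathbb C^j$ by $\Theta(u)=(\tau e^{\mathrm iu_l/\tau})_{l\leq j}$. This map is $1$-Lipschitz and bounded by $t$, and $|\Theta(u)-\Theta(v)|\geq\frac12|u-v|$ when $|u-v|\leq\tau$.

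Let $P$ have diameter at most $1000nt=s/(100\sqrt n)$. If $\rho_j<s$ on $P$, put $f_P=0$. Otherwise, choose $z\in P$ with $\rho_j(z)\geq s$ and a frame of length $j$ on $B(z,s/2)$, with chart $F_P$. This is a frame on $B(x,s/4)$ for every $x\in P$. By Lemma \ref{frame} (2), $F_P$ is $3$-Lipschitz on $P$. Put $f_P=\Theta(F_P/3)$. Let $\eta_{j,k}$ be the map given by Lemma \ref{local} with $b=t$.

Let $x$ and $y$ be as in the statement, and let $P$ contain both. Then $d(x,y)\leq\tau\leq(s/4)/(40n)$. If we had $|F_P(x)-F_P(y)|\leq\frac\varepsilon4d(x,y)$, Lemma \ref{frame} (3) would give $\rho_{j+1}(x)\geq\frac\varepsilon{20}d(x,y)$, contrary to the hypothesis. Hence $|f_P(x)-f_P(y)|\geq\frac\varepsilon{24}d(x,y)$ for every such $P$, and Lemma \ref{local} gives the claim.
\end{proof}

\subsection{The global bi-Lipschitz embedding}

For $k\in\mathbb Z$, let $I_k$ be the set of integers $l$ with
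\begin{equation*}
\frac{2^k}{4\cdot10^5n^2}\leq2^l\leq320\sqrt n\cdot2^k.
\end{equation*}
It has at most $C\log n$ elements. For $1\leq j<4n$, define
\begin{equation*}
g_{j,k}=\bigl(\eta_{j,k},(\psi_{2^l})_{l\in I_k}\bigr).
\end{equation*}
This map is $C\sqrt{\log n}$-Lipschitz and has at most $Cn^2\log^3n$ coordinates. Also, $|g_{j,k}|^2\leq4^k+\sum_{l\in I_k}4^l/n\leq C4^k$. Apply Lemma \ref{whitney} to $\rho_j$ and the maps $g_{j,k}$, with $K=C\sqrt{\log n}$, and call the result $\Phi_j$. Then
\begin{equation*}
\Phi=(\Phi_1,\ldots,\Phi_{4n-1})
\end{equation*}
is $C\sqrt{n\log n}$-Lipschitz and has at most $Cn^3\log^3n$ coordinates.

To prove the lower bound, take $x\neq y$ and write $\delta=d(x,y)$. By \eqref{ends}, there is $1\leq j<4n$ with
\begin{equation*}
\rho_j(x)\geq\varepsilon\delta/20>\rho_{j+1}(x).
\end{equation*}
Choose $k$ with $2^k\leq\rho_j(x)<2^{k+1}$. Then $\delta\leq320\sqrt n\cdot2^k$. If $\delta\leq2^k/(2\cdot10^5n^2)$, we apply Lemma \ref{chart} to $\eta_{j,k}$. Otherwise, the integer $l$ with $2^l\leq\delta<2^{l+1}$ lies in $I_k$, and we apply Lemma \ref{single} to $\psi_{2^l}$. In both cases, Lemma \ref{whitney} gives
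\begin{equation*}
|\Phi(x)-\Phi(y)|\geq\tfrac14|g_{j,k}(x)-g_{j,k}(y)|\geq c\,\delta/\sqrt n.
\end{equation*}
So $\Phi$ has distortion at most $Cn\sqrt{\log n}$.

Finally, let $Y$ be the whole Alexandrov space. It is separable by \eqref{pack}. Choose increasing finite subsets with dense union, and embed each of them as above, sending a fixed point to the origin. The target and the constants do not depend on the subset. A diagonal subsequence converges on the union, and the limit extends to $Y$ by continuity with the same bounds. This proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{finite}}

Here the Whitney decompositions come from counting points, as in measured descent \cite{KLMN}. Let $X$ have $N$ points. For $1\leq j\leq\log_2N$, let $\rho_j(x)$ be the least radius $R$ such that $\overline B(x,R)$ contains at least $2^j$ points. This function is $1$-Lipschitz.

For $l\in\mathbb Z$, apply Lemma \ref{entropy} with the counting measure and $r=2^l$, and let $\kappa_l$ be the corresponding function $\kappa$. Composing with $T_{2^l}$, we get a $1$-Lipschitz map $\varphi_l$ with $|\varphi_l|=2^l$ and
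\begin{equation}\label{sep}
|\varphi_l(x)-\varphi_l(y)|\geq\frac{2^l}{600M\sqrt{\kappa_l(x)}}\quad\text{if}\quad d(x,y)\geq2^l.
\end{equation}
We may take its values in $\R^N$. The maps $g_k=(\varphi_{k-1},\ldots,\varphi_{k+3})$ satisfy the hypotheses of Lemma \ref{whitney} with $K=10$. Let $\Phi_j$ be the map that this lemma gives for $\rho_j$. Then $\Phi=(\Phi_j)_j$ is $C\sqrt{\log N}$-Lipschitz.

Take $x\neq y$, and choose $r=2^l$ with $r\leq d(x,y)<2r$. Put
\begin{equation*}
a=\#B(x,r/6),\qquad b=\#B(x,3r).
\end{equation*}
After exchanging $x$ and $y$ if necessary, we may assume $a\leq\#B(y,r/6)$. The two small balls are disjoint and lie in $B(x,3r)$, so $b\geq2a$. Let $\nu$ be the number of integers $j$ with $a<2^j\leq b$. Then $\nu\geq1$ and $\nu\geq\log_2(b/a)-1$, which gives
\begin{equation*}
\kappa_l(x)\leq1+\log(b/a)\leq3\nu.
\end{equation*}

For each of these $j$, we have $r/6\leq\rho_j(x)<3r$. So the integer $k$ with $2^k\leq\rho_j(x)<2^{k+1}$ satisfies $k-1\leq l\leq k+3$, and $\varphi_l$ is a component of $g_k$. By Lemma \ref{whitney} and \eqref{sep},
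\begin{equation*}
|\Phi(x)-\Phi(y)|^2\geq\frac\nu{16}\cdot\frac{r^2}{(600M)^2\kappa_l(x)}\geq\frac{c\,d(x,y)^2}{M^2}.
\end{equation*}
Thus $\Phi$ has distortion at most $CM\sqrt{\log N}$. The two special cases follow from the values of $M$ quoted in Section 2. \qed

\begin{remark}
By Theorem \ref{main} and \cite{KN}, the worst Euclidean distortion of an $n$-dimensional Alexandrov space of nonnegative curvature lies between $c\sqrt n$ and $Cn\sqrt{\log n}$. Our bound is the product of a factor $\sqrt n$, which is lost at a single scale, and a factor $\sqrt{n\log n}$, which counts the scales in use at a point. For flat tori, \cite{ART} pays only one of these factors. We do not know whether this is possible in general, so the exact exponent remains open.
\end{remark}

\end{document}
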